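\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\rd}{\,\mathrm{d}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\gb}{\mathfrak{b}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\conv}{\operatorname{conv}}
\renewcommand{\Re}{\operatorname{Re}}

\title[Attractive Robin Laplacian on polygons]{Regular polygons maximize the principal eigenvalue of the attractive Robin Laplacian at fixed perimeter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Laplacian with an attractive Robin condition on a planar polygon. For every $N\geq3$ and every value of the Robin parameter, we prove that the regular $N$-gon is the only maximizer of the principal eigenvalue among the polygons, convex or not, with at most $N$ sides and given perimeter. Under an area constraint, we obtain the same conclusion for triangles at every coupling, as conjectured by Krej\v{c}i\v{r}\'{\i}k, Lotoreichik and Vu, and for convex $N$-gons below a coupling independent of $N$. The proof bounds the quadratic form by a sum of corner energies, each depending on a single angle, and compares these energies by means of an Airy stress function.
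\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Context: shape optimization for the attractive Robin Laplacian}
Let $\Omega\subset\R^2$ be a bounded connected Lipschitz domain with outward normal $\nu$, and let $\alpha>0$. We study the problem
\[
-\Delta u=\lambda u\ \ \text{in }\Omega,\qquad \partial_\nu u=\alpha u\ \ \text{on }\partial\Omega .
\]
Its principal eigenvalue $\lambda(\Omega,\alpha)$ is the minimum of $\cQ_\alpha[\Omega](u)/\|u\|^2_{L^2(\Omega)}$ on $H^1(\Omega)\setminus\{0\}$, where
\[
\cQ_\alpha[\Omega](u):=\int_\Omega|\nabla u|^2-\alpha\int_{\partial\Omega}u^2 .
\]
It is negative, and $\lambda(c\Omega,\alpha)=c^{-2}\lambda(\Omega,c\alpha)$ for $c>0$.

Bareket \cite{Ba77} conjectured that the disk maximizes $\lambda(\Omega,\alpha)$ at fixed area. Freitas and Krej\v{c}i\v{r}\'{\i}k \cite{FK15} showed that this is true for small $\alpha$ and false for large $\alpha$, and the threshold is determined in \cite{DSZ26}. When the perimeter is fixed, the disk is the maximizer for all $\alpha$. This is due to Antunes, Freitas and Krej\v{c}i\v{r}\'{\i}k \cite{AFK17}; see \cite{BFNT19,Zh26} for higher dimensions. The proofs of the perimeter inequality use test functions of a distance function, in the tradition of \cite{PW61}.

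\subsection{The problem for polygons}
For the Dirichlet Laplacian, P\'olya and Szeg\H{o} \cite{PS51} asked whether the regular $N$-gon plays the role of the disk among $N$-gons. In the attractive Robin case, the corners govern the regime of large $\alpha$. If $\Omega$ is a polygon with smallest angle $\omega$, then
\begin{equation}\label{E:LP}
\lambda(\Omega,\alpha)\sim-\frac{\alpha^2}{\sin^2(\omega/2)}\qquad(\alpha\to+\infty),
\end{equation}
see Levitin and Parnovski \cite{LP08}, and Bruneau and Popoff \cite{BP16} for corner domains in any dimension. Formula \eqref{E:LP} favors equiangular polygons but does not distinguish between them, since the lengths of the sides only enter through exponentially small terms \cite{HP15,Kh18}.

Laugesen \cite{La19} proved that the square is optimal among rectangles. Krej\v{c}i\v{r}\'{\i}k, Lotoreichik and Vu \cite{KLV23} conjectured that the equilateral triangle is optimal among triangles of given area. They proved local optimality for small $\alpha$, gave sufficient conditions for the inequality at small and large $\alpha$, and also discussed the perimeter constraint. Local results for quadrilaterals are in \cite{CL24}. Chen and Cheng \cite{CC26} compared the regular polygons with each other, and proved that their eigenvalues are monotone in $N$ under either constraint. We know of no earlier result that compares the regular $N$-gon with all $N$-gons at every coupling, even for $N=3$.

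There are two obstacles. The ground state of the regular polygon is not explicit in general. Moreover it concentrates at the vertices as $\alpha$ grows, so a test function that is constant on the boundary cannot give a sharp bound.

\subsection{Results}
Polygons are open and bounded by a simple closed polygonal line. We write $\Per$ for the perimeter and $|\cdot|$ for the area.

\begin{theorem}\label{T:perimeter}
Let $N\geq3$ and let $\Omega$ be a polygon with at most $N$ sides. Let $\Omega^\sharp$ be a regular $N$-gon with $\Per(\Omega^\sharp)=\Per(\Omega)$. Then
\[
\forall\alpha>0,\qquad \lambda(\Omega,\alpha)\leq\lambda(\Omega^\sharp,\alpha),
\]
and the inequality is strict unless $\Omega$ is a regular $N$-gon. The same holds for every bounded connected Lipschitz domain whose convex hull is a polygon with at most $N$ sides.
\end{theorem}

In particular, at fixed perimeter the eigenvalue of the regular $N$-gon increases strictly with $N$, which recovers one of the results of \cite{CC26}. For the area constraint we have the next two statements. The first one settles the conjecture of \cite{KLV23}.

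\begin{theorem}\label{T:triangle}
For every $\alpha>0$, the equilateral triangle is the only maximizer of $\lambda(\cdot,\alpha)$ among the triangles of given inradius. The same holds at given area and at given perimeter.
\end{theorem}

\begin{theorem}\label{T:area}
Let $N\geq4$, let $\Omega$ be a convex polygon with at most $N$ sides, and let $\Omega^\star$ be a regular $N$-gon with $|\Omega^\star|=|\Omega|$. If $\alpha^2|\Omega|\leq\pi/16$, then $\lambda(\Omega,\alpha)\leq\lambda(\Omega^\star,\alpha)$, and the inequality is strict unless $\Omega$ is a regular $N$-gon.
\end{theorem}

We do not settle the area constraint for $N\geq4$ and arbitrary $\alpha$.

The proof of Theorem \ref{T:perimeter} goes as follows. To each vertex of a convex polygon we attach a function on its tangent sector, made of rigid copies of a part of the ground state of the regular polygon. The test function is the maximum of these functions. Convexity properties of the ground state show that their overlaps can be discarded, at the price of an explicit correction. We are left with a sum of corner energies, and a conservation law shows that this sum is largest when the angles are equal.

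\subsection{Organisation of the article}
Section \ref{S:hull} contains the reduction to convex polygons. The ground state of the regular polygon is studied in Section \ref{S:regular}. In Section \ref{S:corner} we define and compare the corner energies, and in Section \ref{S:upper} we build the test function. The theorems are proved in Section \ref{S:proofs}, and Section \ref{S:appl} gives two applications.

\section{Perimeters and convex hulls}\label{S:hull}

We use the following classical facts in the plane.
\begin{enumerate}
\item[(P1)] A bounded convex domain $K$ with support function $h_K$ has perimeter $\int_{\mathbb S^1}h_K$ (Cauchy's formula).
\item[(P2)] If a bounded set $F$ contains a connected open set $S$, then $\Per(F)\geq\Per(\conv S)$. This follows from Crofton's formula, since every line that meets $\conv S$ meets $S$.
\item[(P3)] $\Per(F\cap S)+\Per(F\cup S)\leq\Per(F)+\Per(S)$.
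\item[(P4)] Among the polygons with at most $N$ sides and given perimeter, the regular $N$-gon is the only one of largest area.
\end{enumerate}

The argument of the next lemma is that of \cite[Lemma 3.2]{Zh26}, applied to the convex hull.

\begin{lemma}\label{L:hull}
Let $\Omega$ be a bounded connected Lipschitz domain and $K=\conv\Omega$. If $\Omega\neq K$ and $\lambda(K,\alpha)<-\alpha^2$, then $\lambda(\Omega,\alpha)<\lambda(K,\alpha)$.
\end{lemma}

\begin{proof}
Write $\lambda(K,\alpha)=-k^2$, and let $u>0$ be a ground state on $K$. It is continuous on $\overline K$. Take $c>\max u^2$, and let $g$ be equal to $c$ in $\Omega$, to $c-u^2$ in $K\setminus\Omega$, and to $0$ elsewhere. By the coarea formula and (P2), the total variation of $g$ is at least $c\Per(K)$. After simplification, this reads
\[
\int_{\partial K}u^2\leq\int_{\partial\Omega}u^2+\int_{K\setminus\Omega}|\nabla(u^2)| .
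\]
Since $\cQ_\alpha[K](u)+k^2\int_Ku^2=0$, we get
\[
\cQ_\alpha[\Omega](u)+k^2\int_\Omega u^2\leq-\int_{K\setminus\Omega}\Big((|\nabla u|-\alpha u)^2+(k^2-\alpha^2)u^2\Big)<0. \qedhere
\]
\end{proof}

\section{The ground state of the regular polygon}\label{S:regular}

\subsection{Notation}
Put $\theta_*=\pi/N$ and $t_*=\tan\theta_*$. Let $R$ be the regular $N$-gon centered at $0$ with a side on the line $\{x=a\}$, where $a>0$. Its perimeter and area are
\[
L_*=2Nat_*,\qquad A_*=aL_*/2 .
\]
By scaling, we assume from now on that $\lambda(R,\alpha)=-1$, and we set
\[
q[\Omega](u):=\int_\Omega\big(|\nabla u|^2+u^2\big)-\alpha\int_{\partial\Omega}u^2 .
\]
Thus $\lambda(\Omega,\alpha)<\lambda(R,\alpha)$ as soon as $q[\Omega]$ takes a negative value.

Let $U>0$ be the ground state of $R$ with $U(0)=1$. It has the symmetries of $R$, so it is determined by its values on the triangle
\[
T=\{z=(x,y):\ 0<x<a,\ 0<y<t_*x\}.
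\]
We call $\Gamma_0\subset\{y=0\}$, $\Gamma_1\subset\{y=t_*x\}$ and $\Gamma\subset\{x=a\}$ the sides of $T$. The point $z_*=(a,at_*)$ is a vertex of $R$. Let
\[
w=\log U,\qquad s=|\nabla w|,\qquad H=D^2w,\qquad f=\operatorname{tr}H=1-s^2 .
\]
Differentiating the last equation twice gives
\begin{equation}\label{E:H}
(\Delta+2\nabla w\cdot\nabla)H=-2H^2 .
\end{equation}
Differentiating the boundary condition along $\Gamma$, and using $w_{xxx}+w_{xyy}=f_x$, gives
\begin{equation}\label{E:bc}
w_x=\alpha,\qquad w_{xy}=w_{xyy}=0,\qquad w_{xxx}=-2\alpha w_{xx}\qquad\text{on }\Gamma .
\end{equation}

\subsection{Logarithmic convexity}
On a general convex polygon, the logarithm of a Robin ground state need not have any convexity property, because of the corner singularities (see \cite{ACH20} for the repulsive case). Here the symmetry removes the leading singularity.

\begin{lemma}\label{L:convex}
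Let $N\geq3$. Then $\alpha<\cos\theta_*$, the function $w$ belongs to $C^2(\overline R)\cap H^3(T)$, and $H$ is positive definite on $\overline R$.
\end{lemma}

\begin{proof}
Let $\kappa=\alpha/\cos\theta_*$ and $v=\exp(\kappa(x\cos\theta_*+y\sin\theta_*))$. On $\Gamma$ and $\Gamma_1$, the functions $v$ and $U$ satisfy the same boundary conditions. Green's formula gives $(1-\kappa^2)\int_TUv=\int_{\Gamma_0}Uv_y>0$, hence $\kappa<1$.

The function $U$ is smooth on $\overline R$ away from the vertices. Near $z_*$ we use the shift theorem for the Neumann Laplacian in a sector of opening $\omega<\pi$ \cite{Da88,Gr85}: an $H^1$ solution whose Laplacian is in $H^{\sigma-1}$, with $1\leq\sigma<\pi/\omega$, is in $H^{\sigma+1}$ near the vertex. The quotient $U/v$ satisfies Neumann conditions on $\Gamma$ and $\Gamma_1$, and its Laplacian is a linear combination of $U/v$ and its first derivatives. The angle of $T$ at $z_*$ is less than $\pi/2$, so we may take successively $\sigma=1$, $2$ and $2+\epsilon$. Thus $U\in H^{3+\epsilon}(T)\subset C^2(\overline T)$, and $U\in C^2(\overline R)$ by reflection.

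At $z_*$ we have $s=\kappa$. The directions of $\Gamma$ and $\Gamma_1$ are eigenvectors of $H(z_*)$ and are not orthogonal. Hence $H(z_*)=\frac12(1-\kappa^2)\,\mathrm{Id}>0$.

Suppose that the minimum of $w_{\xi\xi}(z)$ over $z\in\overline R$ and unit vectors $\xi$ is nonpositive, and let it be attained at $(z_0,\xi)$. Then $z_0$ is not a vertex, and $w_{\xi\xi}$ is not constant. It is a supersolution by \eqref{E:H}, so $z_0$ lies on an open side, say the one in $\{x=a\}$. There $H$ is diagonal, so we may take $\xi$ along one of the axes. Hopf's lemma gives $\partial_xw_{\xi\xi}(z_0)<0$. This contradicts \eqref{E:bc} in both cases.
\end{proof}

It follows that $s<1$, and that $\nabla w$ is injective on $\overline R$. The map $\nabla w$ sends the sides of $T$ onto those of $\frac\alpha aT$. It is therefore a diffeomorphism from $T$ onto $\frac\alpha aT$, and
\begin{equation}\label{E:grad}
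0<w_x<\alpha,\qquad 0<w_y<t_*w_x\qquad\text{in }T .
\end{equation}
In particular $1\leq U\leq M:=U(z_*)$.

\begin{corollary}\label{C:scale}
For fixed $N\geq3$ and $\alpha>0$, the principal eigenvalue of a regular $N$-gon is less than $-\alpha^2$ and increases strictly with its size.
\end{corollary}

\begin{proof}
The first claim is the inequality $\alpha<1$. For $c>1$, the function $v(z)=U(z/c)^c$ satisfies the Robin condition on $\partial(cR)$, and $\Delta v=(f/c+s^2)v<v$. Integrating against the positive ground state of $cR$ gives $\lambda(cR,\alpha)>-1$.
\end{proof}

\subsection{The principal directions of the Hessian}

\begin{lemma}\label{L:signs}
Let $N\geq4$. Then $w_{xy}\leq0$ and $w_{yy}\geq w_{xx}$ on $\overline T$.
\end{lemma}

\begin{proof}
For $N=4$ we have $U=\cosh(x/\sqrt2)\cosh(y/\sqrt2)$, and the claim is immediate. Let $N\geq5$ and set
\[
Y=U\,(w_{yy}-w_{xx}-2iw_{xy}),\qquad C=\{\rho e^{i\varphi}:\ \rho\geq0,\ 0\leq\varphi\leq2\theta_*\}.
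\]
Since $2\theta_*<\pi/2$, it suffices to prove that $Y$ takes its values in $C$.

\emph{Step A: a variational problem for $Y$.}
We have $H^2=fH-(\det H)\,\mathrm{Id}$, so \eqref{E:H} gives $\Delta Y=(1-2f)Y$. By symmetry, $Y$ is real on $\Gamma_0$ and $\Re Y$ has zero normal derivative there. The same holds for $e^{-2i\theta_*}Y$ on $\Gamma_1$. By \eqref{E:bc}, $Y$ is real on $\Gamma$ and $\partial_x\Re Y=\alpha fU$ there.

Let $\cX$ be the real vector space of the functions $Z\in H^1(T;\mathbb C)$ whose traces lie in $\R$ on $\Gamma_0\cup\Gamma$ and in $e^{2i\theta_*}\R$ on $\Gamma_1$. Then $Y\in\cX$ and
\begin{equation}\label{E:weak}
\forall Z\in\cX,\qquad \gb(Y,Z):=\Re\int_T\big(\nabla Y\cdot\nabla\overline Z+(1-2f)Y\overline Z\big)=\alpha\int_\Gamma fUZ .
\end{equation}
Indeed, this is Green's formula when $Z$ vanishes near $z_*$, and such functions are dense in $\cX$.

For $Z\in\cX$, let $Z^+$ and $Z^-$ be the pointwise projections of $Z$ onto $C$ and onto its polar cone. The complex plane splits into four sectors, on each of which these two maps are complementary orthogonal projections. Hence $Z=Z^++Z^-$ and $\gb(Z^+,Z^-)=0$. The polar cone contains $-1$ and $-e^{2i\theta_*}$. Therefore $Z^\pm\in\cX$, and $\pm Z^\pm\geq0$ on $\Gamma$.

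\emph{Step B: $\gb$ is positive definite.}
Let $\mu(a)$ be the lowest eigenvalue of $\gb$ on $\cX$. Here $N$ is fixed, and $\alpha$ is determined from $a$ by the condition $\lambda(R,\alpha)=-1$. After rescaling to a fixed triangle, $U$ depends continuously on $a$ in $H^1$, and $0<f\leq1$. So $\mu$ is continuous on $(0,+\infty)$. The space $\cX$ contains no nonzero constant, hence $\mu(a)>0$ for small $a$ by the Poincar\'e inequality. It remains to show that $\mu$ does not vanish.

Suppose that $\mu(a)=0$, and let $Z\neq0$ be in the kernel. Since $\gb\geq0$ and $\gb(Z^+,Z^+)+\gb(Z^-,Z^-)=0$, both $Z^+$ and $Z^-$ are in the kernel. So we may assume that $Z$ does not change sign on $\Gamma$. Then \eqref{E:weak} gives $Z=0$ on $\Gamma$. Together with the natural boundary condition, this means that $\Re Z$ has zero Cauchy data on $\Gamma$. By unique continuation, $\Re Z=0$ in $T$. On $\Gamma_1$ we then have $Z\in i\R\cap e^{2i\theta_*}\R=\{0\}$, and the same argument gives $\Re(e^{-2i\theta_*}Z)=0$ in $T$. Hence $Z=0$, a contradiction.

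\emph{Step C: conclusion.}
By \eqref{E:weak}, we have $\gb(Y^-,Y^-)=\gb(Y,Y^-)\leq0$. Thus $Y^-=0$.
\end{proof}

\subsection{Comparison with the values on the apothem}
From now until the end of Section \ref{S:upper}, we assume that $N\geq4$. Set
\[
e=U^2+|\nabla U|^2,\qquad p=U^2-|\nabla U|^2=fU^2,
\]
and let $u_0(x)$, $e_0(x)$, $p_0(x)$ be the values of $U$, $e$, $p$ at $(x,0)$. For $\tau\geq1$ we define
\[
x_\tau=\max\{x\in[0,a]:\ u_0(x)\leq\tau\},\qquad \beta(\tau)=\frac{u_0'(x_\tau)}{u_0(x_\tau)} .
\]
The function $\beta$ is nondecreasing, and equals $\alpha$ for $\tau\geq u_0(a)$.

\begin{proposition}\label{P:apothem}
The function $p_0$ is nondecreasing. On $\overline T$ we have
\[
\text{\rm(i)}\ \ p(x,y)\geq p_0(x)\geq1,\qquad
\text{\rm(ii)}\ \ |\nabla U|\geq U\beta(U),\qquad
\text{\rm(iii)}\ \ xU_y-yU_x\geq0 .
\]
\end{proposition}

\begin{proof}
We compute
\[
p_x=2U^2(w_xw_{yy}-w_yw_{xy}),\qquad p_y=2U^2(w_yw_{xx}-w_xw_{xy}).
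\]
Both are nonnegative by Lemmas \ref{L:convex} and \ref{L:signs} and by \eqref{E:grad}. Since $p(0)=1$, this proves the monotonicity of $p_0$ and (i).

For the other claims we use the hodograph variables $(s,\varphi)$, defined by $\nabla w=s\,\xi_1$ with $\xi_1=(\cos\varphi,\sin\varphi)$. Put $\xi_2=(-\sin\varphi,\cos\varphi)$ and $B_{jk}=\xi_j\cdot H^{-1}\xi_k$. Then
\[
z_s=H^{-1}\xi_1,\qquad z_\varphi=sH^{-1}\xi_2,\qquad B_{11}=\frac{w_s}s,\qquad B_{12}=\frac{w_\varphi}{s^2}.
\]
Since $H>0$ and $\operatorname{tr}H=f$, the number $b=B_{11}-1/f$ is positive, and
\[
B_{22}=\frac1f+\frac{f^{-2}+B_{12}^2}{b}.
\]
The $\xi_2$-component of the identity $z_{s\varphi}=z_{\varphi s}$ reads
\[
\partial_\varphi B_{12}+B_{11}-\partial_s(sB_{22})=0 .
\]
This is a quasilinear equation for $w(s,\varphi)$, in which neither $w$ nor $\varphi$ appears explicitly. Its principal part
\[
\frac{f^{-2}+B_{12}^2}{b^2}\,w_{ss}-\frac{2B_{12}}{bs}\,w_{s\varphi}+\frac1{s^2}\,w_{\varphi\varphi}
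\]
is elliptic. Hence $w_\varphi$ solves a linear elliptic equation without zeroth order term, and obeys the strong maximum principle.

As a function of $z$, we have $w_\varphi=(-w_y,w_x)\cdot H^{-1}\nabla w$, which is continuous on $\overline T$. It vanishes on $\Gamma_0\cup\Gamma_1$, where $\nabla w$ is an eigenvector of $H$. On $\Gamma$ it equals $\alpha w_y(w_{yy}^{-1}-w_{xx}^{-1})$, which is nonpositive by Lemma \ref{L:signs}. Thus $w_\varphi\leq0$ everywhere.

At a point where $s\geq\alpha$, (ii) is obvious. If $s<\alpha$, then $w(s,\varphi)\leq w(s,0)$, and $\beta(e^{w(s,0)})=s$. This gives (ii). Finally $\partial_s(z\cdot\xi_2)=B_{12}\leq0$, and $z=0$ at $s=0$. So $z\cdot\xi_2\leq0$, which is (iii).
\end{proof}

\section{Corner energies}\label{S:corner}

\subsection{Test functions on sectors}
We extend $U$ from $\overline T$ to the set $\{0\leq x\leq a,\ y\leq t_*x\}$ by
\[
\widehat U(x,y)=U(x,\max(y,0)),\qquad\text{and we put}\qquad \widehat e=\widehat U^2+|\nabla\widehat U|^2 .
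\]
For $y\leq0$ we have $\widehat e=e_0(x)$. The energy per unit length of this flat part is
\[
\gamma:=\int_0^ae_0(x)\rd x-\alpha u_0(a)^2 .
\]
For $\theta\in[0,\pi/2)$ and $t=\tan\theta$, let
\begin{equation}\label{E:v}
y_\theta=a\min(t,t_*),\qquad v_\theta(x)=y_\theta-t(a-x).
\end{equation}
The line $y=v_\theta(x)$ is obtained by turning $\Gamma_1$ about $z_*$ if $\theta\geq\theta_*$, and about the center of $R$ if $\theta\leq\theta_*$. In both cases $v_\theta(x)\leq t_*x$ on $[0,a]$.

Let $\Sigma$ be an open sector of opening $\pi-2\theta$. For $z\in\Sigma$, let $d$ be the distance from $z$ to $\partial\Sigma$, and let $\ell\geq td$ be the distance from the vertex to a nearest point of $\partial\Sigma$. We define a Lipschitz function on $\Sigma$ by
\begin{equation}\label{E:usector}
u_\Sigma(z)=\widehat U(a-d,\,y_\theta-\ell)\ \ \text{if }d\leq a,\qquad u_\Sigma(z)=1\ \ \text{if }d\geq a .
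\end{equation}
For large $\ell_0$, the part $\{d<a,\ \ell<\ell_0\}$ of the sector carries the energy
\begin{equation}\label{E:energysector}
\int_{\{d<a,\ \ell<\ell_0\}}\big(|\nabla u_\Sigma|^2+u_\Sigma^2\big)-\alpha\int_{\partial\Sigma\cap\{\ell<\ell_0\}}u_\Sigma^2=2\gamma\ell_0+2V(\theta),
\end{equation}
where, with an oriented inner integral,
\[
V(\theta):=\int_0^a\!\!\int_0^{v_\theta(x)}\widehat e(x,y)\rd y\rd x-\alpha\int_0^{y_\theta}U(a,y)^2\rd y-\gamma y_\theta .
\]

A correction will be needed for the sharp corners. For $0\leq x<a$, define $\vartheta(x)\geq\theta_*$ by $\tan\vartheta(x)=at_*/(a-x)$. With $g(\theta)=\tan\theta-\theta$, put
\[
m_\theta(x)=(a-x)\big(g(\theta)-g(\vartheta(x))\big)_+,\qquad m_\theta(a)=0 .
\]
The \emph{corner energy} is
\begin{equation}\label{E:defE}
E(\theta):=V(\theta)+\frac{a^2}2\tan\theta+\int_0^a\big(e_0(x)-1\big)m_\theta(x)\rd x .
\end{equation}
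Since $q[R](U)=0$, we have $V(\theta_*)=-\gamma at_*$. Hence
\begin{equation}\label{E:values}
E(0)=0,\qquad 2NE(\theta_*)=-A_*-(\gamma-a)L_* .
\end{equation}

\subsection{The stress function}
The equation $\Delta U=U$ implies that the stress tensor $e\,\mathrm{Id}-2\nabla U\otimes\nabla U$ is divergence free. As in plane elasticity, it therefore derives from an Airy function. That is, there is a unique $\Phi\in C^2(\overline R)$ with
\[
D^2\Phi=p\,\mathrm{Id}+2\nabla U\otimes\nabla U,\qquad \Phi(0)=0,\qquad\nabla\Phi(0)=0 .
\]
It has the symmetries of $R$. For any orthonormal pair $(\xi,\eta)$,
\begin{equation}\label{E:Phi2}
\Phi_{\xi\xi}=e-2U_\eta^2\leq e,\qquad \Phi_{\xi\eta}=2U_\xi U_\eta .
\end{equation}
On $\Gamma_0$ we have $\Phi_y=0$ and $\Phi_{xx}=e_0$. On $\Gamma$ we have $\Phi_{xy}=\alpha(U^2)_y$. It follows that
\begin{equation}\label{E:Phix}
\Phi_x=\alpha U^2+\gamma\qquad\text{on }\Gamma .
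\end{equation}
Let $\Psi(z)=\Phi(z)-\frac12|z|^2$. By Proposition \ref{P:apothem}(i), $\Psi$ is convex. It is even in $y$, so $y\mapsto\Psi(a,y)$ is nondecreasing on $[0,at_*]$.

\begin{proposition}\label{P:tangent}
For all $\theta\in[0,\pi/2)$, we have $E(\theta)\leq E(\theta_*)-\Psi(z_*)(\theta-\theta_*)$.
\end{proposition}

\begin{proof}
The function $E$ is continuous. We show that $E'\leq-\Psi(z_*)$ for $\theta>\theta_*$, and that $E'\geq-\Psi(z_*)$ for $\theta<\theta_*$. Let $t=\tan\theta$, $\xi=(\cos\theta,\sin\theta)$ and $\eta=(-\sin\theta,\cos\theta)$.

\emph{Case $\theta>\theta_*$.}
The line $y=v_\theta(x)$ meets $\Gamma_0$ at $x_1=a(1-t_*/t)$, and $\vartheta(x)<\theta$ exactly when $x<x_1$. We have
\begin{align*}
V'(\theta)&=-(1+t^2)\Big(\int_0^{x_1}(a-x)e_0\rd x+\int_{x_1}^a(a-x)\,e(x,v_\theta(x))\rd x\Big),\\
\frac{\rd}{\rd\theta}\int_0^a(e_0-1)m_\theta\rd x&=t^2\int_0^{x_1}(a-x)e_0\rd x-\frac{a^2}2(t^2-t_*^2).
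\end{align*}
Therefore
\[
E'(\theta)=\frac{|z_*|^2}2-\int_0^{x_1}(a-x)e_0\rd x-(1+t^2)\int_{x_1}^a(a-x)\,e(x,v_\theta(x))\rd x .
\]
Taylor's formula, from $0$ to $(x_1,0)$ and then from $(x_1,0)$ to $z_*$, gives
\[
\Phi(z_*)=\int_0^{x_1}(a-x)e_0\rd x+(1+t^2)\int_{x_1}^a(a-x)\,\Phi_{\xi\xi}(x,v_\theta(x))\rd x .
\]
By \eqref{E:Phi2}, we conclude that $E'(\theta)\leq-\Psi(z_*)$.

\emph{Case $\theta<\theta_*$.}
Now $v_\theta(x)=tx$ and $y_\theta=at$. By \eqref{E:Phix},
\[
V'(\theta)=(1+t^2)\Big(\int_0^ax\,e(x,tx)\rd x-a\,\Phi_x(a,at)\Big).
\]
On the segment $y=tx$ we have $U_\xi\geq0$ by \eqref{E:grad}, and $U_\eta\geq0$ by Proposition \ref{P:apothem}(iii). So $\Phi_{\xi\eta}\geq0$ there, and
\[
\Phi_x(a,at)=\int_0^a(\Phi_{\xi\xi}-t\,\Phi_{\xi\eta})(x,tx)\rd x\leq\int_0^a\Phi_{\xi\xi}(x,tx)\rd x .
\]
Using also $e\geq\Phi_{\xi\xi}$, we obtain
\[
V'(\theta)\geq-(1+t^2)\int_0^a(a-x)\,\Phi_{\xi\xi}(x,tx)\rd x=-\Phi(a,at).
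\]
Since $m_\theta=0$, this gives $E'(\theta)\geq-\Psi(a,at)\geq-\Psi(z_*)$.
\end{proof}

\section{Upper bound: construction of the test function}\label{S:upper}

In this section, $\Omega$ is a convex polygon with $n\leq N$ vertices, whose area $A$ and perimeter $L$ satisfy
\begin{equation}\label{E:hyp}
A\leq A_*,\qquad L\geq L_* .
\end{equation}
Let $\Sigma_1,\dots,\Sigma_n$ be its tangent sectors at the vertices, so that $\Omega=\bigcap_i\Sigma_i$. Their openings are written $\pi-2\theta_i$, and $\sum_i\theta_i=\pi$. We denote by $t_i$, $y_i$, $v_i$, $m_i$, $d_i$, $\ell_i$ and $u_i$ the objects attached to $\Sigma_i$ in Section \ref{S:corner}. If $n<N$, we put $\theta_i=0$ for $n<i\leq N$. For these indices $t_i$, $y_i$, $v_i$, $m_i$ and $E(\theta_i)$ vanish.

Our test function is
\[
u=\max_{1\leq i\leq n}u_i\qquad\text{on }\Omega .
\]

\begin{proposition}\label{P:main}
Under \eqref{E:hyp}, we have $q[\Omega](u)\leq(A-A_*)+(\gamma-a)(L-L_*)$.
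\end{proposition}

\subsection{Decomposition of the energy}
Let $d_\Omega=\min_id_i$ be the distance to $\partial\Omega$, and let $\rho$ be the inradius of $\Omega$. Then $A\geq\rho^2\sum_it_i\geq N\rho^2t_*$, so $\rho\leq a$. Since $U_y\geq0$ in $T$, we have
\[
u_0(a-d_\Omega)\leq u\leq M .
\]
In particular $u>1$ almost everywhere, and $u\geq u_0(a)$ on $\partial\Omega$.

In $\Sigma_i\cap\{d_i<a\}$ we write
\begin{equation}\label{E:split}
|\nabla u_i|^2+u_i^2=p_0(a-d_i)+2u_i\beta(u_i)|\nabla u_i|+r_i,
\end{equation}
where
\[
r_i=\big(u_i^2-|\nabla u_i|^2-p_0(a-d_i)\big)+2|\nabla u_i|\big(|\nabla u_i|-u_i\beta(u_i)\big).
\]
We set $r_i=0$ where $d_i\geq a$. By Proposition \ref{P:apothem}, $r_i\geq0$. Moreover $r_i=0$ where $\ell_i\geq y_i$.

At almost every point of $\Omega$, there is an index $i$ with $u=u_i$, $\nabla u=\nabla u_i$ and $d_\Omega\leq d_i<a$. Since $p_0$ is nondecreasing, it follows that
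\[
|\nabla u|^2+u^2\leq p_0(a-d_\Omega)+2u\beta(u)|\nabla u|+\sum_{i\leq n}r_i .
\]
For $0<x\leq a$ and $1<\tau<M$, let
\[
\Omega_x=\{z\in\Omega:\ d_\Omega(z)>a-x\},\qquad S_\tau=\{z\in\Omega:\ u(z)<\tau\}.
\]
As $\beta=\alpha$ on $[u_0(a),M]$, the boundary term is
\[
-\alpha\int_{\partial\Omega}u^2=-\alpha M^2L+\int_1^M2\tau\beta(\tau)\,\mathcal H^1\big(\partial\Omega\cap\{u<\tau\}\big)\rd\tau .
\]
The coarea formula now gives
\begin{multline}\label{E:coarea}
q[\Omega](u)\leq A+\int_0^a\big(p_0(x)-1\big)\Per(\Omega_x)\rd x\\
+\int_1^M2\tau\beta(\tau)\Per(S_\tau)\rd\tau-\alpha M^2L+\sum_{i\leq n}\int_{\Sigma_i}r_i .
\end{multline}
Here $\Per(S_\tau)$ includes the part of $\partial S_\tau$ lying on $\partial\Omega$.

On a single sector, the same computation is an identity. Let $S_{i,\tau}=\{z\in\Sigma_i:\ u_i(z)<\tau\}$. Outside a bounded set, it coincides with the sector $\{d_i>a-x_\tau\}$. So there is a number $\delta_i(\tau)$ such that, for all large $\ell_0$,
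\[
\mathcal H^1\big(\partial S_{i,\tau}\cap\{\ell_i<\ell_0\}\big)=2\ell_0-\delta_i(\tau).
\]
The substitution $\tau=u_0(x)$ turns $2\tau\beta(\tau)\rd\tau$ into $2u_0'(x)^2\rd x$, and $p_0+2u_0'^2=e_0$. Hence
\begin{equation}\label{E:gamma}
\int_0^ap_0(x)\rd x+\int_1^M2\tau\beta(\tau)\rd\tau-\alpha M^2=\gamma .
\end{equation}
Integrating \eqref{E:split} and comparing with \eqref{E:energysector}, we get
\begin{equation}\label{E:V}
-2t_i\int_0^a(a-x)p_0(x)\rd x-\int_1^M2\tau\beta(\tau)\delta_i(\tau)\rd\tau+\int_{\Sigma_i}r_i=2V(\theta_i).
\end{equation}

\subsection{Perimeters of the sublevel sets}
The next lemma shows that the losses of length at the different corners add up, even when the corners interact or some sides disappear.

\begin{lemma}\label{L:lengths}
For $0<x\leq a$ and $1<\tau<M$,
\begin{align*}
\Per(\Omega_x)&\leq L-2(a-x)\sum_{i\leq n}t_i+2\sum_{i\leq n}m_i(x),\\
\Per(S_\tau)&\leq L-\sum_{i\leq n}\delta_i(\tau)+2\sum_{i\leq n}m_i(x_\tau).
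\end{align*}
\end{lemma}

\begin{proof}
\emph{Step A: nonempty sets.} In this case we prove the inequalities without the terms $m_i\geq0$. Let $I_i\subset\mathbb S^1$ be the arc of outward normals of $\Omega$ at its $i$-th vertex. It has length $2\theta_i$, and these arcs partition the circle. Let $D_i$ be the triangle cut from the sector $\{d_i>a-x\}$ by a distant line orthogonal to its bisector. Its apex is at distance $(a-x)/\cos\theta_i$ from the vertex of $\Omega$. Therefore, by (P1),
\[
\sum_i\int_{I_i}h_{D_i}=L-2(a-x)\sum_it_i .
\]
Since $\Omega_x\subset D_i$ for all $i$, the first inequality follows.

Now take $x=x_\tau$, and let $F_i=S_{i,\tau}\cap D_i$ and $K_i=\conv F_i$. Then $S_\tau=\bigcap_iF_i$ and
\[
\delta_i(\tau)=2(a-x)t_i+\Per(D_i)-\Per(F_i).
\]
By \eqref{E:grad}, $u_i$ does not increase when one moves away from the vertex parallel to the bisector. So $F_i$ is connected. The closure of $K_i$ contains the two distant vertices of $D_i$, hence $h_{K_i}=h_{D_i}$ outside $I_i$. By (P1) again,
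\[
\Per\Big(\bigcap_iK_i\Big)\leq\sum_i\int_{I_i}h_{K_i}=L-\sum_i\Big(2(a-x)t_i+\Per(D_i)-\Per(K_i)\Big).
\]
For any bounded set $F$ of finite perimeter, (P3) and (P2) give
\[
\Per(F\cap F_i)\leq\Per(F)+\Per(F_i)-\Per(K_i).
\]
We start from $F=\bigcap_iK_i$ and intersect successively with $F_1,\dots,F_n$. This yields $\Per(S_\tau)\leq L-\sum_i\delta_i(\tau)$.

\emph{Step B: empty sets.} We have to check that the right-hand sides are nonnegative. Let $v_i^-=\max(-v_i,0)$. By \eqref{E:v}, we have $(a-x)t_i\leq y_i+v_i^-(x)$. For $x=x_\tau$, the boundary of $S_{i,\tau}$ contains the two half-lines $\{d_i=a-x,\ \ell_i\geq y_i+v_i^-(x)\}$, so that $\delta_i(\tau)\leq2y_i+2v_i^-(x)$. In view of \eqref{E:hyp}, it suffices to prove that
\begin{equation}\label{E:nonneg}
\sum_{i=1}^N\big(y_i+v_i^-(x)-m_i(x)\big)\leq\frac{L_*}2 .
\end{equation}
For $x<a$ we have $v_i^-(x)=(a-x)(t_i-\tan\vartheta(x))_+$. Hence
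\[
v_i^-(x)-m_i(x)=(a-x)\big(\theta_i-\vartheta(x)\big)_+\leq a(\theta_i-\theta_*)_+ ,
\]
and the left-hand side vanishes for $x=a$. Since $\sum_{i=1}^N(\theta_i-\theta_*)=0$,
\[
a\sum_{i=1}^N(\theta_i-\theta_*)_+=a\sum_{i=1}^N(\theta_*-\theta_i)_+\leq a\sum_{i=1}^N(t_*-t_i)_+=\frac{L_*}2-\sum_{i=1}^Ny_i .
\]
This proves \eqref{E:nonneg}.
\end{proof}

\subsection{Proof of Proposition \ref{P:main}}
We insert Lemma \ref{L:lengths} into \eqref{E:coarea}, which is allowed because $p_0\geq1$ and $\beta\geq0$. By \eqref{E:gamma}, the coefficient of $L$ is $\gamma-a$. The terms containing $m_i$ add up to $2\int_0^a(e_0-1)m_i\rd x$. By \eqref{E:V}, the other terms attached to the $i$-th vertex add up to $2V(\theta_i)+a^2t_i$. With \eqref{E:defE}, we obtain
\[
q[\Omega](u)\leq A+(\gamma-a)L+2\sum_{i=1}^NE(\theta_i).
\]
Since $\sum_{i=1}^N\theta_i=N\theta_*$, Proposition \ref{P:tangent} gives $\sum_{i=1}^NE(\theta_i)\leq NE(\theta_*)$. We conclude with \eqref{E:values}. \qed

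\section{Proofs of the main results}\label{S:proofs}

\subsection{Triangles}
\begin{proof}[Proof of Theorem \ref{T:triangle}]
Take $N=3$ in Section \ref{S:regular}, so that $t_*^2=3$. By scaling, it suffices to compare $R$ with a triangle $\Omega$ of inradius $a$. Write its angles as $\pi-2\theta_i$, and let $t_i=\tan\theta_i$. The segments joining the incenter to the vertices and to the points of tangency cut $\Omega$ into six right triangles. For each $i$, two of them are congruent to $\{0<x<a,\ 0<y<t_ix\}$. On these two we put $u(x,y)=U(x,t_*y/t_i)$.

The values match on all the cuts, so $u\in H^1(\Omega)$. Changing variables and using $q[R](U)=0$, we find
\[
q[\Omega](u)=\frac2{t_*}\Big(\int_TU_y^2\Big)\sum_{i=1}^3\Big(\frac3{t_i}-t_i\Big).
\]
Since $\theta_1+\theta_2+\theta_3=\pi$, we have $t_1t_2t_3=t_1+t_2+t_3$. Thus
\[
\sum_i\frac3{t_i}=\frac{3(t_1t_2+t_2t_3+t_3t_1)}{t_1+t_2+t_3}\leq t_1+t_2+t_3,
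\]
with equality only if $t_1=t_2=t_3$. As $U_y>0$ in $T$, we get $q[\Omega](u)<0$ unless $\Omega$ is equilateral. This proves the statement for the inradius.

At given area or perimeter, the equilateral triangle has the largest inradius. So the other two statements follow from Corollary \ref{C:scale}.
\end{proof}

\subsection{The perimeter constraint}
\begin{proof}[Proof of Theorem \ref{T:perimeter}]
Assume first that $\Omega$ is convex. The case $N=3$ is contained in Theorem \ref{T:triangle}, so let $N\geq4$. After scaling, $\Omega^\sharp=R$ and $L=L_*$. If $\Omega$ is not a regular $N$-gon, then $A<A_*$ by (P4). Proposition \ref{P:main} gives $q[\Omega](u)\leq A-A_*<0$, and therefore $\lambda(\Omega,\alpha)<\lambda(\Omega^\sharp,\alpha)$.

If $\Omega$ is not convex, then $K=\conv\Omega$ is a polygon with at most $N$ sides, and $\Per(K)\leq\Per(\Omega)$ by (P2). By the convex case and Corollary \ref{C:scale},
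\[
\lambda(K,\alpha)\leq\lambda(K^\sharp,\alpha)\leq\lambda(\Omega^\sharp,\alpha)<-\alpha^2 .
\]
Lemma \ref{L:hull} then gives $\lambda(\Omega,\alpha)<\lambda(K,\alpha)$.
\end{proof}

\begin{remark}
Since $u\leq M$, the proof also bounds the deficit. For $N\geq4$ and convex $\Omega$,
\[
\lambda(\Omega^\sharp,\alpha)-\lambda(\Omega,\alpha)\geq|\lambda(\Omega^\sharp,\alpha)|\,\Big(\frac{\min U}{\max U}\Big)^2\Big(\frac{|\Omega^\sharp|}{|\Omega|}-1\Big),
\]
where $U$ is the positive ground state of $\Omega^\sharp$. This is a polygonal counterpart of \cite[Theorem 1.1]{Zh26}.
\end{remark}

\subsection{The area constraint}
\begin{proof}[Proof of Theorem \ref{T:area}]
The quantity $\alpha^2|\Omega|$ is invariant under scaling, so we may assume that $\Omega^\star=R$ and $A=A_*$. If $\Omega$ is not a regular $N$-gon, then $L>L_*$ by (P4). By Proposition \ref{P:main}, it suffices to show that $\gamma<a$.

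We have $\Delta\Phi=2U^2$. With \eqref{E:Phix} and $q[R](U)=0$, this gives
\[
\gamma L_*=2\int_RU^2-\alpha\int_{\partial R}U^2=\int_Rp<\int_RU^2 .
\]
Since $A_*\geq\pi a^2$, the hypothesis implies $4\alpha a\leq1$. By convexity, \eqref{E:grad} and $t_*\leq1$, we have $w\leq xw_x+yw_y\leq2\alpha x$ in $T$. Thus $U^2\leq\exp(x/a)$ in $T$. The mean value of $\exp(x/a)$ on $T$ is $2$. Hence $\gamma L_*<2A_*=aL_*$.
\end{proof}

\section{Applications}\label{S:appl}

Both applications below were considered in \cite[Section 8]{BP16} in the limit $\alpha\to+\infty$. The comparisons we obtain hold for all values of the parameters.

\subsection{The optimal constant in a trace inequality}
For $\varepsilon>0$, let $C(\Omega,\varepsilon)$ be the smallest constant such that
\[
\forall u\in H^1(\Omega),\qquad\|u\|^2_{L^2(\partial\Omega)}\leq\varepsilon\|\nabla u\|^2_{L^2(\Omega)}+C(\Omega,\varepsilon)\|u\|^2_{L^2(\Omega)} .
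\]
It equals $-\varepsilon\lambda(\Omega,1/\varepsilon)$. Theorems \ref{T:perimeter} and \ref{T:triangle} therefore give the following.

\begin{corollary}
For every $\varepsilon>0$, the regular $N$-gon is the only minimizer of $C(\cdot,\varepsilon)$ among the polygons with at most $N$ sides and given perimeter. The equilateral triangle is the only minimizer among the triangles of given area.
\end{corollary}

\subsection{Critical temperature of polygonal superconductors}
Consider a superconductor in zero magnetic field whose surface enhances superconductivity. In the model of \cite{GS07}, its critical temperature is a decreasing affine function of $\lambda(\Omega,\alpha)$, where $\alpha$ depends on the material and on the surface treatment. By Theorem \ref{T:perimeter}, among the polygonal cross-sections with at most $N$ sides and given perimeter, the regular $N$-gon has the lowest critical temperature, whatever the value of $\alpha$.

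\end{document}
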